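\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{Zero estimates for formal leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\AA{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathbb N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\dv}{div}
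\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We bound the order to which a polynomial of degree $d$ can vanish along a formal leaf of an algebraic foliation of arbitrary rank. For a Zariski dense leaf of dimension $r$ in an $n$-fold we obtain the optimal bound $O(d^{n/r})$, unless some subvariety meets the leaf in too large a dimension. In general the exponent is read off from such subvarieties. We also find the exact exponent for the interpolation of jets along the leaf. These results describe the topology of non-adic formal schemes arising from singular foliations.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The formal leaves of an algebraic foliation are usually transcendental. Yasuda \cite{Yasuda} observed that this produces non-adic formal schemes. He moved a formal leaf along a curve into a singular point and showed that, for Jouanolou's foliations, the closure of the resulting family is not adic. One would like to know what its topology is. For a homogeneous foliation, this leads exactly to two classical problems of transcendence theory. To what order can a polynomial of given degree vanish along a leaf? Which degree is needed to prescribe a jet along a leaf? In this paper we study both problems for foliations of arbitrary rank.

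Let $X$ be an affine variety of dimension $n$ with a foliation of rank $r$. Let $L$ be the formal leaf through a smooth point $x$, and suppose that $L$ is Zariski dense. Denote by $T(d)$ the largest finite order of vanishing on $L$ of a polynomial of degree at most $d$. Denote by $D(s)$ the least degree in which polynomials give all functions on $L$ modulo terms of order $s$. Counting dimensions gives $T(d)\gg d^{n/r}$ and $D(s)\gg s^{r/n}$.

For $r=1$, the matching bound $T(d)\ll d^{n}$ is Nesterenko's multiplicity estimate \cite{Nesterenko1,Nesterenko2}, a key step in his proof of the algebraic independence of $\pi$ and $e^{\pi}$. Binyamini \cite{Binyamini1,Binyamini2} gave other proofs, and Binyamini and Salant \cite{BS} recently proved an archimedean version. In higher rank, sharp results are known for invariant foliations on commutative algebraic groups. These are the zero estimates of Philippon \cite{Philippon} and W\"ustholz \cite{Wustholz} and the interpolation estimates of Masser \cite{Masser} and Fischler \cite{Fischler}, which rely on the group structure. For arbitrary foliations, Gabrielov and Khovanskii \cite{GK} proved polynomial bounds for intersection multiplicities on leaves. Cutting the leaf by $r-1$ hyperplanes reduces to rank one and gives $T(d)\ll d^{n-r+1}$, and we know of no better general bound in the literature. The extension of Nesterenko's theory to higher rank is proposed in \cite[\S 6]{Binyamini2}.

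Let $W$ run over the subvarieties of $X$ through $x$, and put
\[
\mu:=\max_{W\ne X}\frac{n-\dim W}{r-\dim (W\cap L)},\qquad
\nu:=\max_{W\ne\{x\}}\frac{\dim (W\cap L)}{\dim W}.
\]
Our main results are that, at every such point $x$,
\[
T(d)\ll d^{\mu}\qquad\text{and}\qquad D(s)\asymp s^{\nu}
\]
(Theorems \ref{thm-zero} and \ref{thm-interpolation}). The constants in the upper bounds do not depend on $x$. If $\dim(W\cap L)\le (r/n)\dim W$ for every $W$, then $T(d)\asymp d^{n/r}$ and $D(s)\asymp s^{r/n}$. For instance, in codimension one we get $T(d)\asymp d^{n/(n-1)}$ as soon as $L$ contains no algebraic curve. For the periods of abelian varieties of dimension $k$ at a Hodge generic point, the exponent drops from $2k^{2}+k+1$ to a number less than $5$ (\S\ref{subsec-examples}). At a very general point of any foliation with dense leaves, $T(d)\asymp d^{\mu}$ (Theorem \ref{thm-general}). We do not claim that $\mu$ is attained at every special point. At singular points of the foliation we obtain the bound $d^{n/r}$ under a higher rank form of Nesterenko's D-property (Corollary \ref{cor-singular}).

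All the upper bounds follow from one estimate for the multiplicity $e_{s}(W)$ of a variety $W$ along the infinitesimal neighborhood of order $s-1$ of $x$ in $L$ (Theorem \ref{thm-main}). Its proof plays two inequalities against each other. The first (\S\ref{subsec-rolle}) compares $e_{2s}(W)$ with $e_{s}(W)$, and is effective when $W$ has equations of small degree. It is a several-variable version, at a fixed scale $s$, of the Rolle lemmas of \cite{Nesterenko2,Binyamini2}. The second (\S\ref{sec-mult}) is effective when $W$ has no such equations. It combines a local Hodge index argument, of the kind used by Teissier \cite{Teissier}, with the structure of the equations of a variety studied by Chardin and Philippon \cite{CP} and by Walsh \cite{Walsh}. Treating zero and interpolation estimates together through Seshadri-type inequalities is an idea of Fischler and Nakamaye \cite{FN1,FN2} in the group case.

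Finally we return to Yasuda's formal schemes (\S\ref{sec-nonadic}). In any dimension and codimension, we show that the ideals defining their special fibers are squeezed between powers of the maximal ideal with exponents of order $s^{1/\mu}$ and $s^{\nu}$, provided that the corresponding leaf of the tangent cone is Zariski dense.

\begin{conv}
We work over $\CC$, and $\NN$ is the set of positive integers. Put $\CC[z]:=\CC[z_{1},\dots,z_{N}]$. A \emph{variety} is an irreducible closed subset $W\subseteq\AA^{N}$. Its ideal is $I(W)$, and $\deg W$ is the degree of its projective closure. For $R\notin I(W)$, we write $W\cdot R$ for the divisor of $R$ on $W$. It is an effective cycle of degree at most $\deg W\deg R$. A subscript $\le t$ means polynomials of degree at most $t$. We write $a\ll b$ if $a\le cb$ for a positive constant $c$, and $a\asymp b$ if $a\ll b\ll a$. For multiplier ideals $\cJ(\fa^{c})$ and the theorems of Nadel and Skoda, we refer to \cite[Ch.\ 9]{Lazarsfeld}.
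\end{conv}

\section{Multiplicities and degrees}\label{sec-mult}

In this section no foliation appears. We prove an inequality for the multiplicity of a variety which cannot be cut out in low degree. We fix a point $x\in\AA^{N}$ with maximal ideal $\fm\subseteq\CC[z]$. The letters $\fc$, $\fc_{i}$ denote $\fm$-primary ideals.

\subsection{Mixed multiplicities}

For a variety $W$ of dimension $m$, let $e(\fc_{1},\dots,\fc_{m};W)$ be the mixed multiplicity of the $\fc_{i}$ in $\cO_{W,x}$ (see \cite[\S1.6.B]{Lazarsfeld}). It is $0$ if $x\notin W$, and it is $1$ if $W=\{x\}$. We extend it linearly to cycles, and write $e(\fc;W)$ if all the $\fc_{i}$ equal $\fc$. In each argument, it turns products of ideals into sums and does not increase when the ideal is enlarged. We have $e(\fm;W)\le\deg W$.

\begin{lem}\label{lem-rees}
Suppose that $x\in W$ and $m\ge1$. Let $\pi:Y\to W$ be a projective resolution with $\fc_{i}\cO_{Y}=\cO_{Y}(-B_{i})$ for $1\le i\le m$. For each prime divisor $E\subseteq\pi^{-1}(x)$, let $v_{E}$ be its valuation and put
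$d_{E}:=(-B_{1})\cdots(-B_{m-1})\cdot E\ge0$. Then, for $R\notin I(W)$,
\[
e(\fc_{1},\dots,\fc_{m};W)=\sum_{E}d_{E}v_{E}(\fc_{m}),\qquad
e(\fc_{1},\dots,\fc_{m-1};W\cdot R)=\sum_{E}d_{E}v_{E}(R).
\]
\end{lem}

\begin{proof}
The first formula is the usual expression $-(-B_{1})\cdots(-B_{m})$ for the mixed multiplicity. The second is the degree formula of Rees \cite{Rees}. It is clear for $m=1$. For $m\ge2$, write $\dv(R)=H+\sum v_{E}(R)E$ on $Y$. This principal divisor has intersection number zero with $(-B_{1})\cdots(-B_{m-1})$, which is a cycle class on the proper scheme $\pi^{-1}(x)$. As $\pi_{*}H=W\cdot R$, the projection formula gives
\[
e(\fc_{1},\dots,\fc_{m-1};W\cdot R)=-(-B_{1})\cdots(-B_{m-1})\cdot H=\sum d_{E}v_{E}(R).\qedhere
\]
\end{proof}

In particular,
\begin{equation}\label{eq-cut}
e(\fc;W)\le e(\fc;W\cdot R)\qquad\text{for }R\in\fc\setminus I(W).
\end{equation}

\subsection{An inequality of Hodge index type}

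If a reduced plane curve $Q=0$ has multiplicity $e$, then it meets a derivative of $Q$ with multiplicity at least $e^{2}-e$. We need the following generalization.

\begin{prop}\label{prop-hodge}
Let $W\subset W'$ be varieties of dimensions $m\ge1$ and $m+1$, with $W$ not contained in the singular locus of $W'$. Let $\eta$ be a derivation of $\CC[z]$ preserving $I(W')$. Let $Q\in I(W)$, and suppose that $R:=\eta Q\notin I(W)$. Then
\begin{equation}\label{eq-hodge}
e(\fc;W)^{2}\le e(\fc;W')\bigl(e(\fc;W)+e(\fc;W\cdot R)\bigr).
\end{equation}
\end{prop}

\begin{proof}
We may suppose that $x\in W$, and we drop $\fc$ from the notation $e(\fc;-)$. Note that $Q\notin I(W')$. Construct $Y\to W'$ by blowing up $\fc$, normalizing, and taking the functorial resolution. Write $\fc\cO_{Y}=\cO_{Y}(-B)$, and let $\tilde W\subset Y$ be the strict transform of $W$. We call a real divisor on $Y$ \emph{vertical} if its support lies in that of $B$. Let $F$ be the vertical part of $\dv(Q)$.

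For $f\in\fc$, the derivation $f\eta$ preserves $\fc$, so it lifts to the blowup. It lifts further to the normalization by \cite{Seidenberg}, and to the functorial resolution by \cite[\S4]{GKK}. The lift preserves $\cO_{Y}(-B)$, so it is tangent to every component $E$ of $B$. Hence $v_{E}(fR)\ge v_{E}(Q)$ for all $f\in\fc$, that is,
\begin{equation}\label{eq-divR}
\dv(R)\ge F-B.
\end{equation}

For vertical divisors $G$ and $G'$, put
\[
\langle G,G'\rangle:=-G\cdot G'\cdot(-B)^{m-1},\qquad
\phi(G):=\tilde W\cdot G\cdot(-B)^{m-1}.
\]
Then $\langle B,B\rangle=e(W')$ and $\phi(B)=e(W)$. Since $-B$ is nef on the fiber over $x$, we have $\langle E,B\rangle\ge0$, and $\langle E,E'\rangle\le0$ for distinct components $E$, $E'$ of $B$. Put $B_{E}:=v_{E}(\fc)E$. For $G=\sum a_{E}B_{E}$,
\[
\langle G,G\rangle=\sum_{E}a_{E}^{2}\langle B_{E},B\rangle-\frac12\sum_{E\ne E'}(a_{E}-a_{E'})^{2}\langle B_{E},B_{E'}\rangle\ge0 .
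\]
Moreover $\dv(Q)-F-\tilde W$ is effective without vertical components, and $\dv(Q)$ is principal. Therefore
\[
0\le\phi(G)\le\langle F,G\rangle\qquad\text{for every effective vertical }G.
\]

Put $\tau:=2e(W)/e(W')$. Write $\tau B-F=G-G'$ with $G$ and $G'$ effective and without common components. Then $\langle G',G\rangle\le0$, so
\[
\phi(G)\le\langle F,G\rangle\le\tau\langle B,G\rangle-\langle G,G\rangle\le\frac{\tau^{2}}{4}\langle B,B\rangle .
\]
The last step is the nonnegativity of the square of $G-\tau B/2$. It follows that
\[
\phi(F)\ge\tau\phi(B)-\phi(G)\ge\tau e(W)-\frac{\tau^{2}}{4}e(W')=\frac{e(W)^{2}}{e(W')}.
\]
Finally we pull \eqref{eq-divR} back to a resolution of $\tilde W$. Lemma \ref{lem-rees} then gives $e(W\cdot R)\ge\phi(F)-e(W)$, which proves the proposition.
\end{proof}

\subsection{Equations of a variety}

In this subsection, the implied constants depend only on $N$.

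\begin{defn}
For a variety $W$, let $\delta(W)$ be the least $t\in\NN$ such that $W$ is an irreducible component of the zero set of $I(W)_{\le t}$. Put $H_{W}(t):=\dim\CC[z]_{\le t}/I(W)_{\le t}$.
\end{defn}

The next two lemmas are essentially known (see \cite{EV,CP}). We include short proofs.

\begin{lem}\label{lem-reduced}
Let $W$ be a variety of dimension $m$. There exist $Q_{1},\dots,Q_{N-m}\in I(W)$ of degree at most $N\delta(W)$ whose differentials are independent at the generic point of $W$.
\end{lem}

\begin{proof}
Suppose $m<N$ and put $\delta:=\delta(W)$. Let $\fa\subseteq\cO_{\PP^{N}}$ be the ideal generated by $I(W)_{\le\delta}$, viewed as a space of sections of $\cO(\delta)$. Let $c\le N$ be its log canonical threshold at the generic point of $W$. At this point, $\cJ(\fa^{c})$ is a proper radical ideal with the same zero set as $\fa$, so it is the ideal of $W$. By Nadel vanishing, $H^{i}(\PP^{N},\cJ(\fa^{c})(N\delta-i))=0$ for $i>0$. Hence $\cJ(\fa^{c})(N\delta)$ is globally generated.
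\end{proof}

\begin{lem}\label{lem-hilbert}
Let $W$ be a variety of dimension $m$. Then $H_{W}(t)\ll t^{m}\deg W$ for $t\in\NN$, and $H_{W}(t)\gg t^{m}\deg W$ for $t\ge2N^{2}\delta(W)$.
\end{lem}

\begin{proof}
The upper bound follows from Chardin's inequality $H_{W}(t)\le\binom{t+m}{m}\deg W$ \cite{Chardin}. For the lower bound, choose linear coordinates such that $(z_{1},\dots,z_{m}):W\to\AA^{m}$ is finite of degree $\deg W$. Let $Q_{i}$ be as in Lemma \ref{lem-reduced}. A general fiber $\Sigma$ consists of $\deg W$ points, at which $\det(\partial Q_{i}/\partial z_{j})_{j>m}\ne0$. For $y\in\Sigma$, write
\[
Q_{i}(y_{1},\dots,y_{m},z_{m+1},\dots,z_{N})=\sum_{j>m}A_{ij}(z)(z_{j}-y_{j})
\]
with $\deg A_{ij}\le N\delta(W)$, and put $P_{y}:=\det(A_{ij})$. Then $P_{y}$ has degree at most $N^{2}\delta(W)\le t/2$. It is nonzero at $y$ and vanishes at the other points of $\Sigma$. So the $P_{y}$ are linearly independent on $\Sigma$ and on all nearby fibers. Hence they are independent over $\CC[z_{1},\dots,z_{m}]$ as functions on $W$. Multiplying them by the monomials in $z_{1},\dots,z_{m}$ of degree at most $t/2$, we get the assertion.
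\end{proof}

\begin{prop}\label{prop-large}
Let $X$ be a variety which is the zero set of polynomials of degree at most $g$. Let $W\subseteq X$ be a variety of dimension $m\ge1$, and suppose that
\[
\delta:=\delta(W)>\delta_{0}:=g(2N^{2})^{N+1}.
\]
Then there exist a variety $W'$ of dimension $m+1$ with $W\subset W'\subseteq X$ and a polynomial $R\notin I(W)$ such that
\[
\deg W'\ll\delta^{-1}\deg W,\qquad\deg R\ll\delta,
\]
and \eqref{eq-hodge} holds for every $\fc$.
\end{prop}

\begin{proof}
Let $t_{0}$ be the largest power of $2N^{2}$ which is less than $\delta$, and put $t_{i}:=t_{0}/(2N^{2})^{i}$ for $0\le i\le N$. Then $t_{i}\asymp\delta$ and $t_{i}\ge g$. Let $Z_{i}$ be the zero set of $I(W)_{\le t_{i}}$, so that $Z_{0}\subseteq\dots\subseteq Z_{N}\subseteq X$. Let $p_{i}$ be the largest dimension of a component of $Z_{i}$ containing $W$. Since $m<p_{0}\le\dots\le p_{N}\le N$, we have $p_{i}=p_{i+1}=:p$ for some $i$.

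Choose a $p$-dimensional component $V\supset W$ of $Z_{i}$, and put $t:=t_{i}$. Then $V$ is also a component of $Z_{i+1}$. Thus
\[
2N^{2}\delta(V)\le t\qquad\text{and}\qquad I(V)_{\le t}=I(W)_{\le t}.
\]
In particular $H_{V}(t)=H_{W}(t)$, and Lemma \ref{lem-hilbert} gives $\deg V\ll\delta^{m-p}\deg W$.

Take $Q_{1},\dots,Q_{N-p}\in I(V)$ as in Lemma \ref{lem-reduced}. Some maximal minor of their Jacobian matrix is not in $I(V)$. It has degree at most $t$, so it is not in $I(W)$ either. Applying Lemma \ref{lem-reduced} to $W$, we extend this list to $Q_{1},\dots,Q_{N-m}\in I(W)$, of degree at most $N\delta$, with independent differentials at the generic point of $W$. Let $W'$ be the unique component of $\{Q_{1}=\dots=Q_{N-m-1}=0\}$ which contains $W$. It has dimension $m+1$ and is smooth at the generic point of $W$. It is a component of the intersection of $V$ with $p-m-1$ of these hypersurfaces. By B\'ezout's theorem,
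\[
\deg W'\le(N\delta)^{p-m-1}\deg V\ll\delta^{-1}\deg W.
\]

Choose a coordinate $m$-form $dz_{I}$ which is nonzero on $W$, and define a derivation $\eta$ by
\[
dz_{I}\wedge dQ_{1}\wedge\dots\wedge dQ_{N-m-1}\wedge df=\eta(f)\,dz_{1}\wedge\dots\wedge dz_{N}.
\]
It kills $Q_{1},\dots,Q_{N-m-1}$, which generate $I(W')$ generically, so it preserves $I(W')$. The polynomial $R:=\eta(Q_{N-m})$ has degree $\ll\delta$ and is not in $I(W)$. Now Proposition \ref{prop-hodge} applies.
\end{proof}

\section{Formal solutions of Pfaff systems}\label{sec-pfaff}

In this section we prove the main estimate. We need neither integrability nor smoothness for it.

\subsection{Formal solutions}\label{subsec-solutions}

Let $X\subseteq\AA^{N}$ be a variety of dimension $n$ and let $\omega_{1},\dots,\omega_{l}$ be polynomial one-forms on $\AA^{N}$. Fix $g\in\NN$ such that $X$ is the zero set of polynomials of degree at most $g$ and the coefficients of the $\omega_{i}$ have degree at most $g$.

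Let $x\in X$. Let $L=\Spf(\hat\cO_{\AA^{N},x}/I_{L})$ be a nonempty formal subscheme of the completion of $X$ at $x$. For $s\in\NN$, put
\[
\fb_{s}:=\CC[z]\cap(I_{L}+\fm^{s}\hat\cO_{\AA^{N},x}).
\]
This is the ideal of polynomials vanishing to order at least $s$ on $L$, and $L=\varinjlim\Spec\CC[z]/\fb_{s}$. We have
\begin{equation}\label{eq-b}
\fb_{1}=\fm,\qquad\fb_{s}=\fb_{2s}+\fm^{s},\qquad\fb_{s}^{2}\subseteq\fb_{2s}.
\end{equation}

\begin{defn}
We call $L$ a \emph{formal solution} if every $\omega_{i}$ pulls back to zero on every $\Spec\CC[z]/\fb_{s}$, that is, if
\[
\omega_{i}\in\fb_{s}\,\Omega^{1}_{\CC[z]}+\CC[z]\,d\fb_{s}\qquad\text{for all }i\text{ and }s.
\]
\end{defn}

A smooth $L$ on which the $\omega_{i}$ vanish is a formal solution. For the rest of this section, we fix a formal solution $L$.

\begin{defn}
For a variety $W$, put $e_{s}(W):=e(\fb_{s};W)$. Let $\lambda(W)$ be the dimension of the common kernel of the $\omega_{i}$ on the tangent space of $W$ at a general point.
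\end{defn}

The number $e_{s}(W)$ is nondecreasing in $s$. Since $\fm^{s}\subseteq\fb_{s}$, we have the trivial bound
\begin{equation}\label{eq-trivial}
e_{s}(W)\le s^{\dim W}\deg W.
\end{equation}

\subsection{An inequality of Rolle type}\label{subsec-rolle}

From \eqref{eq-b} we get $e_{2s}(W)\le2^{\dim W}e_{s}(W)$. We now replace $\dim W$ by $\lambda(W)$, at the cost of an error term coming from a divisor on $W$.

\begin{prop}\label{prop-rolle}
Let $W$ be a variety of dimension $m\ge1$, and put $\lambda:=\lambda(W)$. There is a polynomial $R\notin I(W)$ of degree at most $Ng+N^{2}\delta(W)$ such that for every $s\in\NN$,
\[
e_{2s}(W)\le2^{\lambda}\bigl(e_{s}(W)+m\,e_{2s}(W\cdot R)\bigr).
\]
\end{prop}

\begin{proof}
By the definition of $\lambda$, there is an $m$-form
\[
\Theta=\omega_{i_{1}}\wedge\dots\wedge\omega_{i_{m-\lambda}}\wedge dz_{k_{1}}\wedge\dots\wedge dz_{k_{\lambda}}
\]
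which is nonzero on $W$. Take $Q_{1},\dots,Q_{N-m}$ as in Lemma \ref{lem-reduced}. For a polynomial $m$-form $\alpha$, define the polynomial $J(\alpha)$ by
\[
\alpha\wedge dQ_{1}\wedge\dots\wedge dQ_{N-m}=J(\alpha)\,dz_{1}\wedge\dots\wedge dz_{N}.
\]
At the generic point of $W$, the map $J$ trivializes the line of $m$-forms on $W$. So $R:=J(\Theta)$ is not in $I(W)$, it has the required degree, and for every coordinate $m$-form $dz_{I}$,
\begin{equation}\label{eq-jacobian}
J(dz_{I})\,\Theta=R\,dz_{I}\qquad\text{on }W.
\end{equation}

We may suppose that $x\in W$. Take a projective resolution $Y\to W$ on which $\fb_{1}$, $\fb_{s}$ and $\fb_{2s}$ become the ideals of divisors $B_{1}$, $B_{s}$ and $B_{2s}$. We claim the following. \emph{If $\lambda\le j\le m-1$ and $E$ is a prime divisor over $x$ with $(-B_{s})^{j}(-B_{2s})^{m-1-j}\cdot E>0$, then $v:=v_{E}$ satisfies}
\begin{equation}\label{eq-claim}
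v(R)\ge v(\fb_{2s})-v(\fb_{s}).
\end{equation}

To prove it, we may suppose that $v(\fb_{2s})>v(\fb_{s})$. For a rational form $\alpha$ on $Y$, let $v(\alpha)$ be its order of vanishing along $E$ as a section of $\Omega_{Y}^{\bullet}(\log E)$ at the generic point of $E$. Then $v(df)\ge v(f)$ and $v(\alpha\wedge\alpha')\ge v(\alpha)+v(\alpha')$. In particular $v(dz_{k})\ge v(\fm)$. Since $L$ is a formal solution, we also have $v(\omega_{i})\ge v(\fb_{2s})$. Hence
\begin{equation}\label{eq-theta}
v(\Theta)\ge\lambda\,v(\fm)+(m-\lambda)\,v(\fb_{2s}).
\end{equation}

On the other hand, the elements of $\fb_{2s}$ vanish on $E$ as sections of $\cO_{Y}(-B_{s})$. By \eqref{eq-b} and Nakayama's lemma, $B_{s}=sB_{1}$ near $E$. Putting $k:=m-1-j$, we deduce that $(-B_{1})^{j}(-B_{2s})^{k}\cdot E>0$. Choose general linear combinations $f_{0},\dots,f_{j}$ of generators of $\fm$, and $h_{0},\dots,h_{k}$ of generators of $\fb_{2s}$. They are general sections of base point free systems on $E$. By Bertini's theorem, the zero loci of $f_{1},\dots,f_{j},h_{1},\dots,h_{k}$ meet transversally at some point of $E$ where the sections $f_{0}$ and $h_{0}$ do not vanish. So the $m-1$ functions $f_{i}/f_{0}$ and $h_{i}/h_{0}$ are local coordinates on $E$ there. As $v(f_{0})=v(\fm)\ne0$, the $m$-form
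\[
\sigma:=\frac{df_{0}}{f_{0}}\wedge\bigwedge_{i=1}^{j}d\Bigl(\frac{f_{i}}{f_{0}}\Bigr)\wedge\bigwedge_{i=1}^{k}d\Bigl(\frac{h_{i}}{h_{0}}\Bigr)
\]
has nonzero residue along $E$, that is, $v(\sigma)=0$. Now
\[
f_{0}^{j+1}h_{0}^{k}\,\sigma=df_{0}\wedge\dots\wedge df_{j}\wedge\bigwedge_{i=1}^{k}\Bigl(dh_{i}-\frac{h_{i}}{h_{0}}\,dh_{0}\Bigr)
\]
is a combination of the $dz_{I}$ with coefficients in the valuation ring of $v$. Thus for some $I$,
\[
v(dz_{I})\le(j+1)\,v(\fm)+(m-1-j)\,v(\fb_{2s}).
\]
Combining this with \eqref{eq-jacobian} and \eqref{eq-theta}, we obtain
\[
v(R)\ge v(\Theta)-v(dz_{I})\ge(j+1-\lambda)\bigl(v(\fb_{2s})-v(\fm)\bigr).
\]
Since $j\ge\lambda$ and $v(\fm)\le v(\fb_{s})$, this proves \eqref{eq-claim}.

Let $a_{j}$ be the mixed multiplicity on $W$ of $j$ copies of $\fb_{s}$ and $m-j$ copies of $\fb_{2s}$. Then $a_{0}=e_{2s}(W)$ and $a_{m}=e_{s}(W)$. For every $j$, we have $a_{j}\le2a_{j+1}$ by \eqref{eq-b}. For $j\ge\lambda$, put $d_{E}:=(-B_{s})^{j}(-B_{2s})^{m-1-j}\cdot E$. Lemma \ref{lem-rees} and \eqref{eq-claim} give
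\[
a_{j}-a_{j+1}=\sum_{E}d_{E}\bigl(v_{E}(\fb_{2s})-v_{E}(\fb_{s})\bigr)\le\sum_{E}d_{E}v_{E}(R)\le e_{2s}(W\cdot R).
\]
Hence $a_{0}\le2^{\lambda}a_{\lambda}\le2^{\lambda}(a_{m}+m\,e_{2s}(W\cdot R))$.
\end{proof}

\subsection{The main estimate}

The following theorem says that a bound for $e_{s}$ needs to be checked only on those varieties which are too tangent to the Pfaff system.

\begin{thm}\label{thm-main}
Let $0\le\beta_{0}<\beta_{1}<\dots<\beta_{n}$ be a concave sequence of real numbers, and let $K\ge1$. Suppose that
\[
e_{s}(W)\le K\deg W\cdot s^{\beta_{\dim W}}\qquad(s\in\NN)
\]
for every variety $W\subseteq X$ with $\lambda(W)>\beta_{\dim W}$. Then
\[
e_{s}(W)\ll K\deg W\cdot s^{\beta_{\dim W}}\qquad(s\in\NN)
\]
for every variety $W\subseteq X$. The implied constant depends only on $N$, $g$ and the $\beta_{m}$.
\end{thm}

\begin{proof}
All constants below depend only on $N$, $g$ and the $\beta_{m}$. By monotonicity, it suffices to treat powers of $2$. Fix a power $S$ of $2$, and let $s$, $t$, $u$ range over $\{1,2,4,\dots,S\}$. For a variety $W\subseteq X$ of dimension $m$, put
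\[
\rho_{s}(W):=\frac{e_{s}(W)}{\deg W\cdot s^{\beta_{m}}}.
\]
Let $M_{m}$ be the maximum of $K$ and of the supremum of $\rho_{s}(W)$ over all $s$ and all such $W$. It is finite by \eqref{eq-trivial}, and $M_{0}=K$. We will show that for $1\le m\le n$,
\begin{equation}\label{eq-alternative}
M_{m}\ll M_{m-1},\qquad\text{or else}\qquad m<n\ \text{ and }\ M_{m}^{2}\ll M_{m-1}M_{m+1}.
\end{equation}
Granting this, descending induction on $m$ gives $M_{m}/M_{m-1}\ll1$ for all $m$. Then $M_{m}\ll K$ independently of $S$, which is the theorem.

To prove \eqref{eq-alternative}, we may suppose that $M_{m}>4K$. Choose $W$ and $s$ with $\rho_{s}(W)>M_{m}/2$. By hypothesis, $\lambda(W)\le\beta_{m}$. Put
\[
\Delta:=\deg W,\qquad\delta:=\delta(W),\qquad\kappa:=\beta_{m}-\beta_{m-1}>0.
\]
Let $R$ be as in Proposition \ref{prop-rolle}. The cycle $W\cdot R$ is effective, of dimension $m-1$ and degree $\ll\delta\Delta$. So $e_{t}(W\cdot R)\ll\delta\Delta M_{m-1}t^{\beta_{m-1}}$. As $2^{\lambda(W)}\le2^{\beta_{m}}$, the proposition yields a constant $c$ such that for $t\ge2$,
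\begin{equation}\label{eq-step}
\rho_{t}(W)\le\rho_{t/2}(W)+c\,\delta M_{m-1}t^{-\kappa}.
\end{equation}

Let $u\le s$ be the least power of $2$ with $\rho_{u}(W)>M_{m}/4$. Since $\rho_{1}(W)\le1<M_{m}/4$, we have $u\ge2$ and $\rho_{u/2}(W)\le M_{m}/4$. Summing \eqref{eq-step} over $t=u,2u,\dots,s$, we find
\begin{equation}\label{eq-delta}
M_{m}\ll\delta M_{m-1}u^{-\kappa}.
\end{equation}
If $\delta\le\delta_{0}$, this gives the first alternative of \eqref{eq-alternative}.

Suppose that $\delta>\delta_{0}$. Proposition \ref{prop-large} shows that $m<n$, and provides $W'$ and a polynomial $R'$ with
\[
e_{u}(W)^{2}\le e_{u}(W')\bigl(e_{u}(W)+e_{u}(W\cdot R')\bigr).
\]
The degree bounds of that proposition give
\[
e_{u}(W')\ll\delta^{-1}\Delta M_{m+1}u^{\beta_{m+1}},\qquad
e_{u}(W\cdot R')\ll\delta\Delta M_{m-1}u^{\beta_{m-1}}.
\]
By \eqref{eq-delta}, we also have
\[
e_{u}(W)\le\Delta M_{m}u^{\beta_{m}}\ll\delta\Delta M_{m-1}u^{\beta_{m-1}}.
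\]
In the product the factor $\delta$ cancels. As $e_{u}(W)>\Delta M_{m}u^{\beta_{m}}/4$, we obtain
\[
M_{m}^{2}u^{2\beta_{m}}\ll M_{m-1}M_{m+1}u^{\beta_{m-1}+\beta_{m+1}}.
\]
By concavity, this gives the second alternative of \eqref{eq-alternative}.
\end{proof}

\section{Formal leaves}\label{sec-leaves}

In this section we deduce the zero and interpolation estimates, and show that they are sharp.

\subsection{The exponents of a leaf}

Let $X\subseteq\AA^{N}$ be a variety of dimension $n$. A \emph{foliation} of rank $r\ge1$ on $X$ is a saturated involutive subsheaf $\cF$ of rank $r$ of the tangent sheaf of the smooth locus of $X$. A \emph{smooth point} is a point where $X$ is smooth and $\cF$ is a subbundle. Let $\omega_{1},\dots,\omega_{l}$ generate the module of polynomial one-forms vanishing on $\cF$. At a smooth point, their common kernel on the tangent space of $X$ is the fiber of $\cF$. Let $g$ be as in \S\ref{subsec-solutions}.

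Let $x$ be a smooth point and $L$ the formal leaf through $x$. It is a smooth formal solution of dimension $r$. We suppose that $L$ is Zariski dense in $X$.

\begin{rem}
Density is no restriction. The Zariski closure of $L$ is irreducible and invariant. Its singular locus is invariant too, so it would contain $L$ if it contained $x$. Hence we may always replace $X$ by this closure.
\end{rem}

\begin{defn}
Letting $W$ run over the subvarieties of $X$ through $x$, we put
\[
\mu:=\max_{W\ne X}\frac{n-\dim W}{r-\dim(W\cap L)},\qquad
\nu:=\max_{W\ne\{x\}}\frac{\dim(W\cap L)}{\dim W}.
\]
We say that $L$ is \emph{semistable} if $\dim(W\cap L)\le(r/n)\dim W$ for every $W$.
\end{defn}

We always have $1/\mu\le r/n\le\nu$, and each of these is an equality exactly when $L$ is semistable. For given $N$, the numbers $\mu$ and $\nu$ take finitely many values.

\begin{cor}\label{cor-leaf}
Let $0\le\beta_{0}<\dots<\beta_{n}$ be a concave sequence such that $\dim(W\cap L)\le\beta_{\dim W}$ for all varieties $W\subseteq X$ through $x$. Then
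\[
e_{s}(W)\ll\deg W\cdot s^{\beta_{\dim W}}
\]
for all varieties $W\subseteq X$ and all $s\in\NN$, with a constant depending only on $N$, $g$ and the $\beta_{m}$.
\end{cor}

\begin{proof}
Near $x$, the leaves are the fibers of a holomorphic submersion. If $x\in W$, then the restriction of this submersion to a branch of $W$ has general fibers of dimension $\lambda(W)$. By semicontinuity of the fiber dimension,
\begin{equation}\label{eq-lambda}
\lambda(W)\le\dim(W\cap L).
\end{equation}
If $x\notin W$, then $e_{s}(W)=0$. So Theorem \ref{thm-main} applies with $K=1$.
\end{proof}

\subsection{Zero and interpolation estimates}

\begin{defn}
For $d\in\NN$, let $T(d)$ be the largest $s$ such that $\fb_{s}$ contains a polynomial $P\notin I(X)$ of degree at most $d$. For $s\ge2$, let $D(s)$ be the least $D$ such that $\CC[z]_{\le D}\to\CC[z]/\fb_{s}$ is surjective.
\end{defn}

\begin{thm}\label{thm-zero}
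We have $T(d)\ll d^{\mu}$, with a constant depending only on $N$ and $g$.
\end{thm}

\begin{proof}
By the definition of $\mu$, the sequence $\beta_{m}:=r-(n-m)/\mu$ satisfies the hypothesis of Corollary \ref{cor-leaf}. In suitable formal coordinates $w_{1},\dots,w_{n}$ on $X$, the ideal $\fb_{s}$ becomes $(w_{1},\dots,w_{r})^{s}+(w_{r+1},\dots,w_{n})$. So $e_{s}(X)=s^{r}$. Let $P\in\fb_{s}\setminus I(X)$ have degree at most $d$. From \eqref{eq-cut}, the corollary and $\deg X\le g^{N}$, we get
\[
s^{r}=e_{s}(X)\le e_{s}(X\cdot P)\ll d\,s^{r-1/\mu}.
\]
Hence $s\ll d^{\mu}$.
\end{proof}

\begin{thm}\label{thm-interpolation}
We have $D(s)\asymp s^{\nu}$. The constant in the upper bound depends only on $N$ and $g$.
\end{thm}

\begin{proof}
We apply Corollary \ref{cor-leaf} with $\beta_{m}:=\nu m$. It gives $e_{s}(\Gamma)\ll s^{\nu}\deg\Gamma$ for every curve $\Gamma\subseteq X$. If a curve $\Gamma$ is not contained in $X$, then some equation of $X$ of degree at most $g$ does not vanish on it, and \eqref{eq-cut} gives $e_{s}(\Gamma)\le g\deg\Gamma$. So there is an integer $D\ll s^{\nu}$ with $e_{s}(\Gamma)\le D\deg\Gamma$ for all curves $\Gamma$.

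We now argue as in \cite{CEL}. Take a log resolution of $\fb_{s}$ on $\PP^{N}$. Let $B$ be the divisor defined by $\fb_{s}$, and $H$ the pullback of a hyperplane. The divisor $DH-B$ is nonnegative on contracted curves. On a curve mapping with degree $k$ onto a curve $\Gamma$, it has degree $k(D\deg\Gamma-e_{s}(\Gamma))\ge0$. Thus $DH-B$ is nef, and $(ND+N+1)H-NB$ is nef and big. By Kawamata--Viehweg vanishing,
\[
H^{1}(\PP^{N},\cJ(\fb_{s}^{N})(ND))=0.
\]
By Skoda's theorem, $\cJ(\fb_{s}^{N})\subseteq\fb_{s}$. Both ideals are cosupported at $x$, so $D(s)\le ND$.

For the lower bound, take $W$ with $q:=\dim(W\cap L)=\nu\dim W>0$. The length of $\CC[z]/(\fb_{s}+I(W))$ is $\gg s^{q}$, and it is at most $H_{W}(D(s))\ll D(s)^{\dim W}$. Hence $D(s)\gg s^{\nu}$.
\end{proof}

\subsection{Sharpness of the zero estimate}

For a dominant rational map $\psi:X\dashrightarrow\AA^{k}$ with $k\ge1$, let $r(\psi)$ be the generic rank of $d\psi$ on $\cF$. It is positive, because $L$ is Zariski dense.

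\begin{prop}\label{prop-lower}
For each such $\psi$, we have $T(d)\gg d^{k/r(\psi)}$. In particular, if $L$ is semistable, then $T(d)\asymp d^{n/r}$.
\end{prop}

\begin{proof}
At a general point, $\psi$ maps the leaf onto a smooth germ of dimension $r(\psi)$. If $\binom{a+k}{k}>\binom{s-1+r(\psi)}{r(\psi)}$, then a nonzero polynomial $G$ of degree at most $a$ vanishes to order $s$ on this germ. Clearing denominators in $G\circ\psi$, we get a polynomial of degree $\ll a$, not in $I(X)$, which vanishes to order $s$ on the leaf. The existence of such a polynomial says that a map of vector bundles on the set of smooth points is not injective on a fiber. This is a closed condition, so it holds at $x$ as well. For the last assertion, take $\psi$ generically finite and use Theorem \ref{thm-zero}.
\end{proof}

\begin{thm}\label{thm-general}
Suppose that the very general leaf of $\cF$ is Zariski dense, and let $x$ be a very general point. Then $\mu$ is the maximum of $k/r(\psi)$ over all dominant rational maps $\psi:X\dashrightarrow\AA^{k}$, and $T(d)\asymp d^{\mu}$.
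\end{thm}

\begin{proof}
By Theorem \ref{thm-zero} and Proposition \ref{prop-lower}, it suffices to find $\psi$ with $k/r(\psi)=\mu$. We imitate the construction of the Harder--Narasimhan filtration.

Choose a countable algebraically closed field $k_{0}\subset\CC$ over which $X$ and $\cF$ are defined. We call a point \emph{generic} if it lies on no proper subvariety of $X$ defined over $k_{0}$. The generic points are conjugate under $\mathrm{Aut}(\CC/k_{0})$. So the set of pairs $(\dim W,\dim(W\cap L))$, and hence $\mu$, is the same for all of them. Let $U$ be a variety through a generic point, or an analytic branch of one, and let $L$ be the leaf through that point. Put
\[
h(U):=\mu\dim(U\cap L)-\dim U.
\]
By the definition of $\mu$, we have $h(U)\le h(X)$, with equality for some $U$ of dimension less than $n$. Let $m<n$ be the least dimension in which equality occurs. Choose a variety $W$ of dimension $m$ with $h(W)=h(X)$, and put $q:=\dim(W\cap L)$.

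A $q$-dimensional component of the analytic germ $W\cap L$ is Zariski dense in $W$, since otherwise its closure would have a larger $h$. At its general points, the tangent space of $W$ meets $\cF$ in dimension at least $q$. Together with \eqref{eq-lambda}, this gives $\lambda(W)=q$.

Since $W$ contains a generic point, it belongs to an algebraic family of $m$-dimensional varieties with $\lambda=q$ which dominates $X$. We cut the parameter space down to dimension $n-m$ and pass to a Galois closure. We obtain an \'etale Galois cover $\tilde X$ of an open subset of $X$, and a smooth morphism $f:\tilde X\to Z$ with $\dim Z=n-m$, whose fibers meet the leaves in dimension $q$.

Let $f'$ be a Galois conjugate of $f$. We work near a very general point of $\tilde X$, which we identify with a neighborhood of a generic point of $X$. There $(f,f')$ has constant rank, both on $\tilde X$ and on the leaf $L$. Let $W_{1}$ and $W_{2}$ be the fibers of $f$ and $f'$ through the point, and put
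\[
V:=W_{1}\cap W_{2},\qquad U:=f'^{-1}(f'(W_{1})).
\]
Then $\dim U=2m-\dim V$. The germ $f'(W_{1}\cap L)$ has dimension $q-\dim(V\cap L)$, and the fibers of $f'|_{L}$ have dimension $q$. So $\dim(U\cap L)\ge2q-\dim(V\cap L)$, and
\[
h(U)+h(V)\ge2h(W)=2h(X).
\]
It follows that $h(V)=h(X)$. By the minimality of $m$, we get $W_{1}=V=W_{2}$.

Thus $\ker df$ is Galois invariant, and so is its field of rational first integrals, which has transcendence degree $n-m$. A transcendence basis of the invariant subfield gives a dominant map $\psi:X\dashrightarrow\AA^{n-m}$ with $r(\psi)=r-q$. The equality $h(W)=h(X)$ says that $(n-m)/(r-q)=\mu$.
\end{proof}

\subsection{Examples}\label{subsec-examples}

\begin{expl}\label{expl-codim-one}
Suppose that $r=n-1$. Let $a\le n-2$ be the largest dimension of a variety through $x$ which has a branch contained in $L$. Every variety $W\ni x$ without such a branch meets $L$ in dimension $\dim W-1$. Hence $\mu=(n-a)/(n-a-1)$. If $L$ contains no branch of an algebraic curve, then it is semistable and
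\[
T(d)\asymp d^{n/(n-1)},\qquad D(s)\asymp s^{(n-1)/n}.
\]
\end{expl}

\begin{expl}
Let $G$ be a connected semisimple group and $S$ a smooth affine variety of dimension $r$. Let $X\to S$ be a principal $G$-bundle with a flat connection $\nabla$ whose Galois group is $G$. The horizontal leaves are Zariski dense, and $n=r+\dim G$. The Ax--Schanuel theorem \cite[Theorem A]{BCFN} states the following. If $W\subseteq X$ is a variety and $V\subseteq W\cap L$ is an irreducible analytic set with $\dim W<\dim V+\dim G$, then the image of $V$ lies in a subvariety of $S$ over which the Galois group of $\nabla$ is a proper subgroup of $G$.

Suppose that no such subvariety of positive dimension contains the image of $x$. If $q:=\dim(W\cap L)>0$, then $\dim W\ge q+\dim G$, so $q/\dim W\le r/n$. Thus $L$ is semistable, and
\[
T(d)\asymp d^{\,1+(\dim G)/r}.
\]

For instance, let $S$ be an affine open subset of a fine moduli space of principally polarized abelian varieties of dimension $k$. Let $X$ be the bundle of symplectic bases of the first de Rham cohomology, with the Gauss--Manin connection. The leaves are given by the periods and quasi-periods, $G=\mathrm{Sp}_{2k}$ and $r=k(k+1)/2$. Over a positive-dimensional subvariety through a Hodge generic point, the connected algebraic monodromy group is a nontrivial normal subgroup of $G$ \cite{Andre}, hence is $G$. So at such a point the exact exponent is $(5k+3)/(k+1)<5$, whereas $n-r+1=2k^{2}+k+1$.
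\end{expl}

\subsection{Singular points}

Theorem \ref{thm-main} also applies when the foliation is singular at $x$. We return to the notation of \S\ref{subsec-solutions}.

\begin{cor}\label{cor-singular}
Suppose that $X$ is smooth at $x$ and that $L$ is a smooth formal solution of dimension $r\ge1$. Suppose that there is $\chi\in\NN$ such that
\[
\fm^{\chi}\subseteq I_{L}+I(W)\hat\cO_{\AA^{N},x}
\]
for every variety $W\subseteq X$ with $\lambda(W)>(r/n)\dim W$. Then a polynomial of degree $d\ge1$ which is not in $I(X)$ vanishes on $L$ to order $\ll(\chi^{n}d)^{n/r}$. The constant depends only on $N$ and $g$.
\end{cor}

\begin{proof}
For such $W$, we have $e_{s}(W)\le e(\fm^{\chi};W)\le\chi^{n}\deg W$. So Theorem \ref{thm-main} applies with $\beta_{m}=rm/n$ and $K=\chi^{n}$. We conclude as in Theorem \ref{thm-zero}.
\end{proof}

For a separatrix of a vector field, the varieties $W$ in the corollary are proper invariant subvarieties, and the hypothesis follows from Nesterenko's D-property. Thus we recover his estimate \cite{Nesterenko2} in terms of the total degree.

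\section{Non-adic formal schemes from singular foliations}\label{sec-nonadic}

In this section we apply the above estimates to the formal schemes of \cite[\S7]{Yasuda}, whose construction makes sense in any codimension.

\subsection{Limits of formal leaves}

Let $\cF$ be a foliation of rank $0<r<n$ on $\AA^{n}$, given as the kernel of a polynomial $(n-r)$-form $\alpha$. Pull back $\alpha$ by the homothety of ratio $t$ and divide by the largest possible power of $t$. We get a family of forms $\alpha^{t}$, polynomial in $t$, where $\alpha^{0}$ is the homogeneous part of $\alpha$ of lowest degree. Decomposability and integrability are closed conditions, so $\alpha^{0}$ defines a foliation $\cF_{0}$ of rank $r$. We call it the \emph{tangent cone} of $\cF$ at the origin $o$. We say that $\cF$ is \emph{homogeneous} if $\alpha=\alpha^{0}$.

Fix $p\ne o$ with $\alpha^{0}(p)\ne0$. Let $C=\Spec A$ be the open subset of the line $t\mapsto tp$ where $\alpha^{t}(p)\ne0$. It contains $o$, and $\cF$ is smooth along $C\setminus\{o\}$. The completion of $C\times\AA^{n}$ along the diagonal is
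\[
Z_{C}=\Spf A[[y_{1},\dots,y_{n}]],
\]
where $y$ is the coordinate centered at $tp$. The formal leaves of $\cF$ at the points of $C\setminus\{o\}$ form a formal subscheme of $Z_{C}$. Following \cite{Yasuda}, we denote its closure by $L_{C}$.

We can describe $L_{C}$ explicitly. Let $w$ be the coordinate on $\AA^{n}$ centered at $p$. Let $L$ be the formal leaf of $\cF_{0}$ at $p$, with its ideals $\fb_{s}\subseteq\CC[w]$. The infinitesimal neighborhoods of order $s-1$ of $p$ in the leaves of the $\alpha^{t}$ form a family $\Spec\Lambda_{s}$ over $C$. Here $\Lambda_{s}$ is a quotient of $A[w]$ which is locally free of finite rank over $A$, and $\Lambda_{s}/t\Lambda_{s}=\CC[w]/\fb_{s}$. For $t\ne0$, the homothety carries the leaf of $\alpha^{t}$ at $p$ to the leaf of $\cF$ at $tp$. By the construction of closures in \cite[\S3.6]{Yasuda},
\[
L_{C}=\varinjlim_{s}\Spec A[y]/I_{s},\qquad
I_{s}:=\ker\bigl(A[y]\to\Lambda_{s},\ y\mapsto tw\bigr).
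\]
The fiber of $L_{C}$ over $o$ is $\varinjlim\Spec\CC[y]/\fa_{s}$, where $\fa_{s}$ is the image of $I_{s}$ modulo $t$.

\subsection{The topology of the limit}

Put $\fn:=(y_{1},\dots,y_{n})\subseteq\CC[y]$. Let $a(s)$ be the largest integer and $b(s)$ the smallest integer such that
\[
\fn^{b(s)}\subseteq\fa_{s}\subseteq\fn^{a(s)}.
\]

\begin{thm}\label{thm-nonadic}
Suppose that $L$ is Zariski dense in $\AA^{n}$, and let $\mu$ and $\nu$ be its exponents.
\begin{enumerate}
\item We have $s^{1/\mu}\ll a(s)\le b(s)\ll s^{\nu}$. In particular, if $L$ is semistable, then $a(s)\asymp b(s)\asymp s^{r/n}$.
\item The fiber of $L_{C}$ over $o$ is all of $\Spf\CC[[y]]$, and $L_{C}$ is not adic.
\item If $\cF$ is homogeneous, then $b(s)\asymp s^{\nu}$. If moreover $p$ is very general, then $a(s)\asymp s^{1/\mu}$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) We localize $A$ at $o$. Let $d\ge0$ be the largest integer such that $\fb_{s}$ contains no nonzero polynomial of degree at most $d$. By Theorem \ref{thm-zero}, $d+1\gg s^{1/\mu}$. The monomials $w^{\gamma}$ with $|\gamma|\le d$ are part of a basis of $\Lambda_{s}$. If $\sum c_{\gamma}y^{\gamma}\in I_{s}$, then
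\[
\sum_{|\gamma|\le d}c_{\gamma}t^{|\gamma|}w^{\gamma}\in t^{d+1}\Lambda_{s}.
\]
So $t^{d+1-|\gamma|}$ divides $c_{\gamma}$ for $|\gamma|\le d$. Hence
\begin{equation}\label{eq-chevalley}
I_{s}\subseteq(t,y)^{d+1},
\end{equation}
and $a(s)\ge d+1$.

Next let $s\ge2$ and $D:=D(s)$. By Nakayama's lemma, the $w^{\gamma}$ with $|\gamma|\le D$ span $\Lambda_{s}$. If $|\epsilon|=D+1$, write $w^{\epsilon}=\sum_{|\gamma|\le D}c_{\gamma}w^{\gamma}$ in $\Lambda_{s}$. Then
\[
y^{\epsilon}-\sum_{|\gamma|\le D}c_{\gamma}t^{D+1-|\gamma|}y^{\gamma}\in I_{s},
\]
so $y^{\epsilon}\in\fa_{s}$. Thus $b(s)\le D(s)+1\ll s^{\nu}$ by Theorem \ref{thm-interpolation}.

(2) The first assertion follows from (1). If $L_{C}$ were adic, then by \cite[\S6.2]{Yasuda} it would be defined by an ideal of $A[[y]]$. This ideal would be contained in every $I_{s}A[[y]]$, so it would be zero by \eqref{eq-chevalley}. But $L_{C}\ne Z_{C}$, because $r<n$.

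(3) In this case $\Lambda_{s}=A\otimes\CC[w]/\fb_{s}$. So $I_{s}$ is generated by the homogenizations of the elements of $\fb_{s}$, and $\fa_{s}$ by their parts of top degree. Therefore $a(s)$ is the least degree of a nonzero element of $\fb_{s}$, and $b(s)=D(s)+1$ for $s\ge2$. Now we apply Theorems \ref{thm-interpolation} and \ref{thm-general}.
\end{proof}

\begin{expl}
Let $\cF$ be the cone over a foliation of codimension one on $\PP^{k}$, where $k\ge2$ and $n=k+1$. Suppose that the leaf through the point $[p]\in\PP^{k}$ contains no branch of an algebraic curve through $[p]$. Then $L$ is Zariski dense. It contains the germ of $C$ at $p$, but no branch of an algebraic surface. By Example \ref{expl-codim-one}, $\mu=k/(k-1)$, and clearly $\nu=1$. The projection to $\PP^{k}$ and Proposition \ref{prop-lower} show that $\mu$ is attained. Hence
\[
a(s)\asymp s^{(k-1)/k},\qquad b(s)\asymp s.
\]
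For $k=2$, this covers the foliations without algebraic solutions \cite{Jouanolou} which are used in \cite[\S7.2]{Yasuda}. In that case the bound for $a(s)$ also follows from Nesterenko's theorem.
\end{expl}

\end{document}
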